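# Strange non-chaotic attractors are filled in: Herman's question for analytic cocycles and pinched skew products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman asked in 1983 whether the closure of the strange non-chaotic attractor of a quasiperiodically forced Möbius map has connected fibres. Known positive answers require large coupling and a Diophantine frequency. We give a positive answer for every analytic one-frequency SL(2,ℝ)-cocycle and every irrational frequency. The closure is either the whole torus or a pinched strip, and we determine which case occurs. In particular, an analytic Schrödinger cocycle with positive exponent acts minimally exactly at the spectral energies that are not gap edges. This also holds with several frequencies, for almost every frequency vector. Finally, we prove that the Grebogi–Ott–Pelikan–Yorke attractor is filled in throughout its range of existence.

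## 1. Introduction

### 1.1 The question

Let $\mathbb T=\mathbb R/\mathbb Z$, let $\omega$ be irrational, and let $A:\mathbb T\to \mathrm{SL}(2,\mathbb R)$ be continuous. The projective action of this cocycle is
$$F:\mathbb T\times\mathbb P^1\to\mathbb T\times\mathbb P^1,\qquad F(\theta,x)=(\theta+\omega,A(\theta)x).$$
Put
$$B_n(\theta)=A(\theta-\omega)\cdots A(\theta-n\omega),\qquad L=\lim_{n\to\infty}\frac1n\int\log\|B_n\|\,d\theta .$$
The cocycle is *uniformly hyperbolic* if $\|B_n(\theta)\|\ge ce^{cn}$ for some $c>0$ and all $\theta,n$. This is equivalent to the existence of a continuous hyperbolic splitting [Y]. It is *non-uniformly hyperbolic* if $L>0$ but it is not uniformly hyperbolic.

If $L>0$, Oseledets' theorem gives measurable invariant directions $u(\theta)\ne s(\theta)$, unstable and stable. The lifts $\mu_u,\mu_s$ of Lebesgue measure to their graphs are the only ergodic measures of $F$.

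In the non-uniformly hyperbolic case, the graph of $u$ is a *strange non-chaotic attractor*, and $F$ has a unique minimal set [H]:
$$M=\operatorname{supp}\mu_u=\operatorname{supp}\mu_s .$$
Indeed, a minimal set carrying only one of the two measures would be uniquely ergodic, which would force uniform growth of $\|B_n\|$.

Herman [H, §4.14] asked whether $M$ is *filled in*, that is, whether its fibres $M_\theta$ are connected. Jäger [J] describes the history of this question and of its analogue for pinched skew products.

### 1.2 Previous results

* Jäger [J] proved the filled-in property for pinched skew products with Diophantine frequency and large parameter. For $x\mapsto\alpha|\sin\pi\theta|\tanh x$ and the golden mean he needs $\alpha\ge32$, whereas the attractor exists for all $\alpha>2$ [GOPY, K]. He notes that closing this gap seems out of reach of his method.
* Gröger and Jäger [GJ] confirmed, for large $\alpha$ and Diophantine $\omega$, the conjecture of Ding, Grebogi and Ott [DGO] that this attractor has box dimension 2 and information dimension 1.
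* Bjerklöv [B1] answered Herman's question at the lowest energy of a class of Schrödinger cocycles, with large coupling and Diophantine frequency. Fuhrmann, Gröger and Jäger [FGJ] extended this to a $C^2$-open class of saddle-node families, again by multiscale analysis under largeness and Diophantine assumptions.
* For $C^2$ potentials with exactly two critical points, both non-degenerate, large coupling and Diophantine frequency, Bjerklöv [B2] proved that $F$ is minimal exactly at the spectral energies that are not gap edges.
* For general cocycles, a proper minimal set is a finite union of curves or has at most two points in a generic fibre [BCJL]. This does not decide whether the other fibres are connected. Premonotonic cocycles, a class not homotopic to a constant, act minimally [AK].

### 1.3 New results

Identify $\mathbb P^1$ with $\mathbb R/\mathbb Z$ by the angle divided by $\pi$. Call a continuous family $(A_t)$ of continuous cocycles *monotone* if, for all $\theta$ and $x$, the angle of $A_t(\theta)x$ is nondecreasing in $t$ and that of $A_t(\theta+\omega)A_t(\theta)x$ is strictly increasing. An example is $A$ followed by the rotation through angle $t$.

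**Theorem A.** *Let $\omega$ be any irrational number, and let $A:\mathbb T\to\mathrm{SL}(2,\mathbb R)$ be real-analytic and non-uniformly hyperbolic. Then every fibre of $M$ is connected. More precisely, one of the following holds.*

1. *$M=\mathbb T\times\mathbb P^1$, that is, $F$ is minimal.*
2. *After subtracting a smooth circle-valued function of $\theta$ from the fibre coordinate,*
$$M=\{(\theta,x):\varphi^-(\theta)\le x\le\varphi^+(\theta)\},\qquad 0<\varphi^-\le\varphi^+<1 .$$
*Here $\varphi^\pm$ are semicontinuous invariant graphs. They coincide on a residual set, and almost everywhere they equal $u$ and $s$ in some order. There is a continuous graph $\sigma$, disjoint from $M$, whose iterates $F^n\sigma$ converge strictly monotonically, at every $\theta$, to the boundary graph representing $u$ as $n\to+\infty$ and to the other one as $n\to-\infty$.*

*For any monotone family with $A_0=A$, case 2 holds if and only if $A_t$ is uniformly hyperbolic for all small $t>0$ or for all small $t<0$.*

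*In both cases the graph of $u$ has box dimension 2, and $\mu_u$ has pointwise dimension 1 almost everywhere.*

For an analytic potential $v$, let $S_E=\begin{pmatrix}E-v&-1\\1&0\end{pmatrix}$, and let $\Sigma$ be the spectrum of the associated Schrödinger operators. A *gap edge* is an endpoint of a component of $\mathbb R\setminus\Sigma$.

**Corollary B.** *Let $\omega$ be irrational.*

*(a) Let $E\in\Sigma$ and $L(E)>0$. If $E$ is a gap edge, then $S_E$ is in case 2. Otherwise it acts minimally. This applies to every spectral energy of the almost Mathieu operator, $v=2\lambda\cos2\pi\theta$, for every $|\lambda|>1$.*

*(b) Under the hypotheses of Theorem A, $F$ is minimal if it is topologically transitive, or if it is not homotopic to the identity, or if its fibred rotation number is not in $\mathbb Z\omega+\mathbb Z$.*

Johnson asked whether a quasiperiodic system can have an almost automorphic minimal set while no nonzero multiple of its rotation number lies in the frequency module; see [B2, Remark 2(c)]. Part (b) excludes this for analytic one-frequency cocycles with $L>0$.

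Next consider pinched skew products $T(\theta,x)=(\theta+\omega,g(\theta)f(x))$. As in [K], assume that $f:[0,\infty)\to[0,\infty)$ is $C^1$, bounded, increasing and strictly concave, with $f(0)=0$. Let $\|\cdot\|_{\mathbb T}$ denote distance to $\mathbb Z$, and assume that
$$g(\theta)=e^{w(\theta)}\prod_{i=1}^p\|\theta-c_i\|_{\mathbb T}^{a_i},\qquad p\ge1,\quad a_i>0,\quad w\text{ Lipschitz}.$$
With $X=\sup g\cdot\sup f$, the global attractor $\mathcal A=\bigcap_nT^n(\mathbb T\times[0,X])$ has the form $\{0\le x\le\varphi(\theta)\}$. Here $\varphi$ is an upper semicontinuous invariant graph.

**Theorem C.** *Let $\omega$ be any irrational number, and suppose that $\log f'(0)+\int\log g>0$. Then*
$$\operatorname{supp}\mu_\varphi=\overline{\operatorname{graph}\varphi}=\mathcal A .$$
*The graph of $\varphi$ has box dimension 2, and $\mu_\varphi$ has pointwise dimension 1 almost everywhere, hence information dimension 1.*

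For $\alpha|\sin\pi\theta|\tanh x$ the hypothesis is exactly $\alpha>2$. This closes the gap in [J] and proves the conjecture of [DGO] for this model on its whole parameter range.

**Theorem D.** *Let $v:\mathbb T^d\to\mathbb R$ be real-analytic, with $d\ge2$. For almost every $\omega\in\mathbb T^d$ and every $E\in\Sigma$ with $L(E)>0$, the conclusions of Theorem A and Corollary B(a) hold for $S_E$ over $\mathbb T^d$. The two dimensions are then $d+1$ and $d$.*

The perturbative results in §1.2 also cover finitely smooth cocycles and other nonlinear maps, which we do not treat.

### 1.4 Method

We show that around *every* phase there are arbitrarily small intervals on which $u$ is nearly constant in measure. This alone forces the fibres to be connected. The scales are found by pigeonholing, because an orbit segment whose length is a continued fraction denominator contains only boundedly many resonances.

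Some ingredients adapt known ideas. Shifting a window along an orbit is familiar from [Ji]. Large deviation estimates for arbitrary frequencies go back to [BJ]. Lemma 3.1 is a pointwise relative of the fact that VMO maps have connected essential range [BN].

Throughout, mes is Lebesgue measure, and $I(\theta_0,r)$ is the open interval or cube with centre $\theta_0$ and half-side $r$.

## 2. Good scales at every phase

Let $A$ be analytic over a minimal translation of $\mathbb T^d$, with $L>0$. For each $\eta>0$ there are $C_\eta,y_\eta>0$ such that
$$\|B_n(z)\|+\|B_n'(z)\|\le C_\eta e^{n(L+\eta)}\qquad(n\ge0,\ |\operatorname{Im}z|\le y_\eta).\tag{2.1}$$
Indeed, unique ergodicity gives an $\ell$ with $\sup\|B_\ell\|<e^{\ell(L+\eta)}$ on the real torus [F]. This inequality persists in a thin complex neighbourhood. Submultiplicativity and Cauchy's estimate then give (2.1).

Define
$$\Delta_n(\theta)=nL-\log\|B_n(\theta)\|,\qquad G_n(\varepsilon)=\{\theta:\Delta_N(\theta)\le\varepsilon N\text{ for all }N\ge n\}.$$
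Since $B_N(\theta)=B_n(\theta)B_{N-n}(\theta-n\omega)$, (2.1) gives
$$\Delta_n(\theta)\le\Delta_N(\theta)+o(N),\quad\text{uniformly in }\theta\text{ and }n\le N.\tag{2.2}$$

**Definition.** The cocycle has *property* (G) if, for every $\theta_0$, every $\varepsilon>0$ and every $C\ge1$, there is a sequence $n\to\infty$ along which
$$\frac{\operatorname{mes}(G_n(\varepsilon)\cap I_n)}{\operatorname{mes}I_n}\to1,\qquad I_n=I(\theta_0,e^{-Cn}).$$

**Theorem 2.1.** *For $d=1$, every analytic cocycle with irrational frequency and $L>0$ has property (G).*

In the rest of this section $d=1$. The letter $q$ denotes a continued fraction denominator of $\omega$, and $q'$ is the next one. Recall that $\|q\omega\|_{\mathbb T}\le1/q'$, and that any $q$ consecutive points of an orbit are more than $1/(2q)$ apart.

We also use Pólya's inequality. If $P$ is a monic complex polynomial of degree at most $k$ and $0<t<1$, then
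$$\operatorname{mes}\{\theta\in\mathbb R:|P(\theta)|<t^k\}\le4t.\tag{2.3}$$

**Lemma 2.2.** *There is an integer $D\ge1$ with the following property. Given $\eta>0$, for all sufficiently large $q$, all $N\ge q$ and all $\theta_0\in\mathbb R$, there is a monic polynomial $P$ of degree at most $DN/q$ such that*
$$\Delta_N(\theta)\le\eta N-\log|P(\theta)|\qquad\text{on }I(\theta_0,1/(8q)).$$

*Proof.* Assume $\eta<L/2$. Put $n=N+q$ and $R=1/(4q)$. The $q$ discs of radius $R$ centred at $\theta_0+j\omega$, $0\le j<q$, are disjoint in $\mathbb C/\mathbb Z$.

By Kingman's theorem, for large $q$ the set $\{\|B_n\|\ge e^{n(L-\eta)}\}$ has measure greater than $7/8$. It therefore meets at least $q/2$ of the intervals $I(\theta_0+j\omega,R/2)$. So there is one entry $f$ of $B_n$ such that, for at least $q/8$ indices $j$, some $x_j\in I(\theta_0+j\omega,R/2)$ satisfies
$$|f(x_j)|\ge\tfrac12e^{n(L-\eta)}\ge1 .$$

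On a fixed cylinder $|\operatorname{Im}z|\le\rho$ we have $|f|\le e^{C_0n}$. The Green function of this cylinder, with a real pole, is bounded below by a positive constant on $|\operatorname{Im}z|\le\rho/2$. The Poisson–Jensen formula at one of the points $x_j$ shows that $f$ has at most $C_1n$ zeros in this smaller cylinder. The constant $C_1$ depends only on $A$.

Hence one of the selected discs, say the $j$-th, contains at most $8C_1n/q\le16C_1N/q$ zeros $z_i$. Set $D=\lceil16C_1\rceil$.

Let $b$ be the Blaschke product of this disc with zeros $z_i$. By (2.1) and the maximum principle, the function
$$n(L+\eta)+\log C_\eta-\log|f/b|$$
is harmonic and nonnegative on the disc. At $x_j$ it is at most $3\eta n$. By Harnack's inequality it is at most $27\eta n$ on the concentric disc of radius $R/2$.

Since $2R\le1$, we have $|b(z)|\ge\prod|z-z_i|$. With $P(\theta)=\prod(\theta+j\omega-z_i)$, it follows that
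$$\log|f(\theta+j\omega)|\ge nL-26\eta n+\log|P(\theta)|\qquad\text{on }I(\theta_0,R/2).$$

Finally,
$$B_n(\theta+j\omega)=B_j(\theta+j\omega)\,B_N(\theta)\,B_{q-j}(\theta-N\omega).$$
Bounding the two outer factors by (2.1) gives $\Delta_N\le54\eta N-\log|P|$ for large $q$. Rename $\eta$. ∎

**Lemma 2.3.** *For every $\varepsilon>0$ there is $c>0$ such that $\operatorname{mes}(\mathbb T\setminus G_q(\varepsilon))\le e^{-cq}$ for all large $q$.*

*Proof.* Cover $\mathbb T$, up to endpoints, by $4q$ intervals as in Lemma 2.2, and take $\eta=\varepsilon/2$. Then (2.3) gives
$$\operatorname{mes}\{\Delta_N>\varepsilon N\}\le16q\,e^{-\varepsilon q/(2D)}\qquad(N\ge q).\tag{2.4}$$

Assume $\varepsilon<L/8$. It suffices to show that, off a set of measure $e^{-cq}$,
$$\Delta_N\le8\varepsilon N\quad\text{for all }N=2^iq\in[2q,2q'].\tag{2.5}$$
Indeed, (2.2) then gives $\Delta_N\le17\varepsilon N$ for $q\le N\le q'$. We then sum the exceptional measures over all denominators from $q$ on, and rename $\varepsilon$.

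Only $O(q)$ of the integers in (2.5) exceed $q'e^{-2Lq}$. Discard the sets (2.4) for these integers and for $N=2q$. Their total measure is exponentially small in $q$.

Consider a remaining $\theta$ and an integer $N=mq\le q'e^{-2Lq}$ with $m\ge2$. Write
$$B_N(\theta)=Q_0\cdots Q_{m-1},\qquad Q_l=B_q(\theta-lq\omega),\qquad Q=Q_0 .$$
Since $\|lq\omega\|_{\mathbb T}\le e^{-2Lq}$, (2.1) gives $\|Q_l-Q\|\le1$. It also gives $\|Q\|\le e^{q(L+\varepsilon)}$. From $Q^2=(\operatorname{tr}Q)Q-1$ we obtain
$$|\operatorname{tr}Q|\ge\|B_{2q}(\theta)\|/\|Q\|-2\ge e^{q(L-3\varepsilon)}-2 .$$

Thus $Q$ has a real eigenvalue $\lambda$ with $|\lambda|\ge\frac12e^{q(L-3\varepsilon)}$. Its spectral projection $\Pi=(Q-\lambda^{-1})/(\lambda-\lambda^{-1})$ has norm $O(e^{4\varepsilon q})=o(|\lambda|)$.

If $|(1-\Pi)x|\le|\Pi x|$, then $|x|\le2|\Pi x|$, and so
$$|\Pi Q_lx|\ge(|\lambda|-2\|\Pi\|)\,|\Pi x|\ge\tfrac12|\lambda|\,|\Pi x|,$$
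$$|(1-\Pi)Q_lx|\le(1+2\|1-\Pi\|)\,|\Pi x|\le\tfrac12|\lambda|\,|\Pi x|.$$
All the $Q_l$ therefore preserve this cone. Starting from the eigenvector, we get $\|\Pi\|\,\|B_N(\theta)\|\ge(|\lambda|/2)^m$. This proves (2.5). ∎

*Proof of Theorem 2.1.* Fix $\theta_0,\varepsilon,C$, and take $c$ from Lemma 2.3. Choose $0<\delta<1/2$ with
$$(2L+1)\delta<\varepsilon,\qquad DC\delta<\varepsilon,\qquad C\delta<c .$$
Put $\tau=\delta^{2D+2}$ and let $q\to\infty$. Lemma 2.2 provides monic polynomials $P$ of degree at most $D$ with
$$\Delta_q\le o(q)-\log|P|\qquad\text{on }I(\theta_0,1/(8q)).\tag{2.6}$$

*A non-resonant block.* Let $t_i=\lfloor\delta^{2i}q\rfloor$. For $0\le i\le D$ let
$$Q_i(\theta)=B_{t_i-t_{i+1}}(\theta-t_{i+1}\omega),$$
so that $B_q=B_{t_{D+1}}Q_D\cdots Q_0$. We claim that, for large $q$, some $i$ satisfies
$$\|Q_i(\theta_0)\|\ge e^{(t_i-t_{i+1})L-\tau q}.\tag{2.7}$$

Suppose not. The derivative bound in (2.1) then gives $\|Q_i\|\le e^{(t_i-t_{i+1})L-\tau q+o(q)}$ on $I(\theta_0,e^{-\tau q})$, for every $i$. Hence $\Delta_q\ge(D+1)\tau q-o(q)$ throughout that interval. But (2.6) and (2.3), with $t=e^{-\tau q}/4$, give a point of the interval at which $\Delta_q\le D\tau q+o(q)$. This contradiction proves the claim.

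Fix such an $i$, and set
$$a=t_{i+1},\qquad n=\lfloor\delta^{2i+1}q\rfloor,\qquad b=t_i .$$
These integers are all comparable to $q$. Up to bounded errors, $a=\delta n$, $n=\delta b$ and $\tau q\le\delta n$. We verify $\Delta_N\le\varepsilon N$ on most of $I_n$ in three ranges of $N$.

*The range $n\le N\le b$.* Since $Cn\ge2\tau q-O(1)$, (2.1) and (2.7) give $\|Q_i(\theta)\|\ge\frac12\|Q_i(\theta_0)\|$ on all of $I_n$. Moreover $B_b=B_aQ_i$ and $\|B_a^{-1}\|=\|B_a\|$. Therefore, on $I_n$,
$$\Delta_b\le2aL+\tau q+o(q)\le(2L+1)\delta n+o(n).$$
By (2.2), $\Delta_N\le\varepsilon n\le\varepsilon N$.

*The range $b\le N\le q$.* Use (2.6) and (2.3) with $t=e^{-Cn}/q$. Outside a proportion $2/q$ of $I_n$,
$$\Delta_q\le DCn+o(q)=DC\delta b+o(b).$$
By (2.2), $\Delta_N\le\varepsilon b\le\varepsilon N$.

*The range $N\ge q$.* By Lemma 2.3 the exceptional set has measure at most $e^{-cq}$. This is $o(\operatorname{mes}I_n)$, because $n\le\delta q$ and $C\delta<c$. ∎

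## 3. Connected fibres

**Lemma 3.1.** *Let $Y$ be a compact metric space and $u:\mathbb T^d\to Y$ a measurable map. Suppose that for every $\theta_0$ there are $r_k\to0$ and $y_k\in Y$ such that the average of $\operatorname{dist}(u,y_k)$ over $I(\theta_0,r_k)$ tends to $0$. Then every fibre of $\operatorname{supp}\mu_u$ is connected.*

*Proof.* The fibre over $\theta$ is the decreasing intersection of the essential ranges of $u$ on the cubes $I(\theta,r)$. These ranges are compact, so it suffices to show that each is connected.

Suppose that the essential range on a cube $I$ splits into nonempty compact sets $Y_0,Y_1$ at distance $\eta>0$. Both $E=I\cap u^{-1}(Y_0)$ and $I\setminus E$ have positive measure. Slide a small cube from a density point of one set to a density point of the other. This gives a closed cube $J_0\subset I$ in which $E$ has density exactly $1/2$.

Among the $2^d$ dyadic children of such a cube, one has density at least $1/2$ and one has density at most $1/2$. Sliding again gives a subcube of half the side in which the density is exactly $1/2$. We obtain nested cubes $J_k$, shrinking to a point $\theta_0$.

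For every small $r$, the cube $I(\theta_0,r)$ contains some $J_k$ of side at least $r/2$. So both $E$ and its complement have density at least $4^{-d}/2$ in $I(\theta_0,r)$.

Every $y\in Y$ is at distance at least $\eta/2$ from $Y_0$ or from $Y_1$. The average of $\operatorname{dist}(u,y)$ over $I(\theta_0,r)$ is therefore at least $4^{-d-1}\eta$, for all $y$ and all small $r$. This contradicts the hypothesis. ∎

**Standing assumptions, until the end of §4.** The cocycle $A$ is analytic and non-uniformly hyperbolic over a minimal translation of $\mathbb T^d$. Both $A$ and the inverse cocycle, $A(\theta-\omega)^{-1}$ over $-\omega$, have property (G). For $d=1$ this last assumption is automatic by Theorem 2.1.

We identify directions with unit vectors and put $\operatorname{dist}(x,y)=|x\wedge y|$. Write $G_n=G_n(L/4)$. These sets increase to a set of full measure.

Let $u_n(\theta)$ be the major axis of the image of the unit circle under $B_n(\theta)$. For any vector $x$, the component of $B_nx$ orthogonal to $u_n$ has length at most $|x|/\|B_n\|$. Applying this to the vector most expanded by $B_{N+1}=B_N\,A(\cdot-(N+1)\omega)$ gives
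$$\operatorname{dist}(u_{N+1},u_N)\le\frac{\sup\|A\|}{\|B_N\|\,\|B_{N+1}\|}.$$
So $u_N$ converges on $G_n$. Its limit is the Oseledets direction $u$, and on $G_n$ we have
$$\operatorname{dist}(u,u_n)=O(e^{-3nL/2}),$$
$$|B_n^{-1}u|\le\|B_n\|^{-1}+\|B_n\|\operatorname{dist}(u,u_n)=O(e^{-nL/4}).\tag{3.1}$$

Fix $\theta_0$ and $C\ge1+2L$, and let $n\to\infty$ along a sequence given by (G). For $\theta\in I_n$, (2.1) gives $\|B_n(\theta)-B_n(\theta_0)\|\le1$. Hence the image of any unit vector under $B_n(\theta)$ has component at most 2 orthogonal to $u_n(\theta_0)$. It follows that $\operatorname{dist}(u_n(\theta),u_n(\theta_0))\le2/\|B_n(\theta)\|$. Consequently
$$\|B_n(\theta_0)\|\ge e^{3nL/4}-1,\qquad \sup_{\theta\in G_n\cap I_n}\operatorname{dist}(u(\theta),u_n(\theta_0))\to0.\tag{3.2}$$

By (G) and (3.2), Lemma 3.1 applies to $u$. **Thus every fibre of $M$ is connected.**

## 4. The dichotomy

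### 4.1 The strip

Suppose that $M\ne\mathbb T^d\times\mathbb P^1$. Then no fibre of $M$ is the whole circle, since the iterates of a full fibre are dense. So the complement $V$ of $M$ is an open set whose fibres are nonempty open arcs.

The set $V$ has a smooth section. To construct one, take locally constant sections and average them by a smooth partition of unity, forming the average inside the arc $V_\theta$. The result is smooth because a compact subarc of $V_\theta$ stays in $V_{\theta'}$ for $\theta'$ near $\theta$.

Subtract this section from the fibre coordinate. Then
$$M=\{\varphi^-\le x\le\varphi^+\},\qquad 0<\varphi^-\le\varphi^+<1,$$
where $\varphi^+$ is upper semicontinuous and $\varphi^-$ is lower semicontinuous.

The region
$$\tilde V=\{\varphi^+<x<\varphi^-+1\}\subset\mathbb T^d\times\mathbb R$$
projects homeomorphically onto $V$. The image of the zero section under $F$ lies in $V$, so it lifts to a continuous graph in $\tilde V$. Hence $F$ is homotopic to the identity and has a lift $\tilde F$ preserving $\tilde V$.

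This lift is increasing on fibres, so the graphs $\varphi^\pm$ are invariant. Each therefore equals $u$ or $s$ almost everywhere. Since $u(\theta)$ and $s(\theta)$ are distinct points of $M_\theta$ for almost every $\theta$, both possibilities occur. Reflecting the fibre if necessary, we assume that $\varphi^+=u$ and $\varphi^-=s$ almost everywhere.

By minimality, the graph of $\varphi^+$ is dense in $M$. So $\varphi^-=\varphi^+$ at the continuity points of $\varphi^+$, which form a residual set.

### 4.2 Every orbit outside $M$ crosses the complement

**Lemma 4.1.** *Let $\gamma$ be a continuous graph in $\tilde V$. For every $(\theta_0,x)\in\tilde V$ there is $j\ge1$ such that $\tilde F^{-j}(\theta_0,x)$ lies strictly above $\gamma$.*

*Proof.* Suppose not. Then the backward orbit stays in the compact region $K$ between $\varphi^-$ and $\gamma$. This region projects injectively to $\mathbb T^d\times\mathbb P^1$. So the invariant probability measures on $K$ are the measures $p\mu_u+(1-p)\mu_s$, carried by the graphs $\varphi^\pm$.

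Choose $C\ge1+2L$ such that $e^C$ exceeds the Lipschitz constant of $\tilde F^{-1}$. Take $n\to\infty$ as in (3.2), and choose $\theta_n\in G_n\cap I_n$ with $u(\theta_n)=\varphi^+(\theta_n)$.

The accumulation points of $u(\theta_n)$ lie in $M_{\theta_0}$. By (3.2), $\operatorname{dist}(x,u_n(\theta_0))$ is therefore bounded away from zero. For large $n$,
$$|B_n(\theta_0)^{-1}x|\ge\|B_n(\theta_0)\|\operatorname{dist}(x,u_n(\theta_0))\ge e^{nL/2}.\tag{4.1}$$

Consider the empirical measures of the first $n$ backward iterates of $(\theta_0,x)$, and those of $(\theta_n,\varphi^+(\theta_n))$. Along a subsequence they converge to invariant measures on $K$. Let $p$ and $p'$ be the respective weights of $\mu_u$.

The continuous function $\psi(\theta,y)=\log|A(\theta)y|$ has integral $L$ for $\mu_u$ and $-L$ for $\mu_s$. Its sum over the first $n$ backward iterates of $(\theta,y)$ is $-\log|B_n(\theta)^{-1}y|$. Thus (4.1) and (3.1) give
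$$p<\tfrac12<p'.$$

On the other hand, $\varphi^+(\theta_n)<x$ for large $n$, by upper semicontinuity. So the backward orbit of $(\theta_n,\varphi^+(\theta_n))$ lies below that of $(\theta_n,x)$. By the choice of $C$, the latter stays within $o(1)$ of the orbit of $(\theta_0,x)$ for $n$ steps. Integrating the fibre coordinate gives
$$(p-p')\int(\varphi^+-\varphi^-)\,d\theta\ge0 .$$
The integral is positive, so $p\ge p'$. This is a contradiction. ∎

For a graph $\gamma$, write $\tilde F\gamma$ for its image graph. Apply Lemma 4.1 to $\gamma\equiv1$ and to the points of $\gamma$ itself. By compactness, there is $N$ with
$$\min_{1\le j\le N}\tilde F^j\gamma<\gamma .$$
For small $\beta>0$, the same inequality holds for the map $\tilde H$ obtained by following $\tilde F$ with the vertical translation by $\beta$. Put
$$\sigma=\min_{0\le j<N}\tilde H^j\gamma .$$
Then $\sigma$ is continuous and $\varphi^+<\sigma\le1$. Also $\tilde H\sigma=\min_{0\le j\le N}\tilde H^j\gamma\le\sigma$, which means that
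$$\tilde F\sigma\le\sigma-\beta.\tag{4.2}$$

The graphs $\tilde F^n\sigma$ therefore decrease strictly. If their limit at some $\theta_0$ were $x>\varphi^+(\theta_0)$, the backward orbit of $(\theta_0,x)$ would stay below $\sigma$. This contradicts Lemma 4.1. Hence $\tilde F^n\sigma\downarrow\varphi^+$ everywhere.

Lemma 4.1 for the inverse cocycle, with the fibre reflected, gives $\tilde F^{-n}\sigma\uparrow\varphi^-+1$ in the same way. This establishes case 2.

### 4.3 Monotone families

A reflection of the fibre is compensated by replacing $t$ with $-t$. We use this freely.

*Case 2 implies one-sided uniform hyperbolicity.* Let $\tilde F_t$ be the lifts depending continuously on $t$ with $\tilde F_0=\tilde F$. Fix a small $t>0$. By (4.2), strict monotonicity and compactness, there is $c>0$ with
$$\tilde F_t^2\varphi^+\ge\varphi^++c,\qquad \tilde F_t^2\sigma\le\sigma-c .$$
The lengths of the arcs $J_\theta=[\varphi^+(\theta),\sigma(\theta)]$ are bounded away from 0 and 1. The map $F_t^2$ sends $J_\theta$ into $J_{\theta+2\omega}$, at distance at least $c$ from the endpoints. It therefore contracts the Hilbert metrics of these arcs by a uniform factor less than 1.

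So the length of $F_t^{2n}J_\theta$ decays exponentially, uniformly in $\theta$. A matrix $Q\in\mathrm{SL}(2,\mathbb R)$ multiplies lengths of arcs by at least $\|Q\|^{-2}$. Hence $A_t$ is uniformly hyperbolic.

*The converse.* This direction is classical, and we include a proof. Suppose that $A_t$ is uniformly hyperbolic for $0<t\le t_0$. Its unstable direction $u^t(\theta)$ is jointly continuous in $(t,\theta)$.

Use $u^{t_0}$ as the zero section. Choose lifts $\tilde F_t$, continuous in $t\in[0,t_0]$, such that $\tilde F_{t_0}$ preserves $\{x=0\}$. By continuity in $t$, each $\tilde F_t$ with $t>0$ preserves the lifts of the graph of $u^t$.

By monotonicity, each region $\{x\le k\}$ with $k\in\mathbb Z$ is forward invariant under $\tilde F_t$. A lift of the graph of $u^t$ is a minimal set, so it lies in such a region as soon as it meets it. Thus some lift lies in $\{0\le x\le1\}$.

A Hausdorff limit of these lifts as $t\to0$ is a nonempty compact set $K\subset\{0\le x\le1\}$ with $\tilde F_0K=K$. By strict monotonicity, $K=\tilde F_0^2K\subset\{x<1\}$. Its projection is a proper closed invariant set, so $F$ is not minimal.

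### 4.4 Dimensions

In both cases $M$ has positive volume. It is contained in the closure of the graph of $u$, so that graph has box dimension $d+1$.

For $\theta,\theta'\in G_n$, put $e_j=B_j(\theta)^{-1}u(\theta)$ and $e_j'=B_j(\theta')^{-1}u(\theta')$. Since $\det A=1$,
$$|e_{j-1}\wedge e'_{j-1}-e_j\wedge e_j'|\le\text{const}\cdot|\theta-\theta'|\,|e_j|\,|e_j'| .$$
Summing over $j$ and using (3.1) shows that $u$ is Lipschitz on $G_n$.

If $\theta\in G_n$ is a density point, the ball of radius $r$ about $(\theta,u(\theta))$ therefore has $\mu_u$-measure comparable to $r^d$. So the pointwise dimension is $d$ almost everywhere. This completes the proof of Theorem A. ∎

### 4.5 Proof of Corollary B

(a) The $E$-derivative of the angle of $S_E\binom ab$ has the sign of $-a^2$. If $a=0$, the image vector has nonzero first coordinate. So the family $t\mapsto S_{E-t}$ is monotone.

By Johnson's theorem [Jo], $S_E$ is uniformly hyperbolic exactly when $E\notin\Sigma$. Now apply Theorem A. For the almost Mathieu operator, $L(E)\ge\log|\lambda|$ by [H].

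(b) In case 2, the open band between $F\sigma$ and $\sigma$ is wandering, so $F$ is not transitive. By §4.1, $F$ is homotopic to the identity, and its rotation number is zero in the new coordinate. In the original coordinate it is $k\omega$ modulo 1, where $k$ is the degree of the subtracted section. ∎

## 5. Pinched skew products: proof of Theorem C

Write $T_{\theta,j}(x)$ for the fibre coordinate of $T^j(\theta-j\omega,x)$. Then
$$\varphi(\theta)=\lim_{j\to\infty}T_{\theta,j}(X),\qquad T_{\theta,j}(\varphi(\theta-j\omega))=\varphi(\theta).$$
In the coordinate $\log x$, each nonzero fibre map has derivative $xf'(x)/f(x)\in[0,1)$. These maps therefore never increase logarithmic distances. They contract them uniformly on each compact subinterval of $(0,\infty)$.

Choose $x_*\in(0,X)$ so small that
$$h=\log g+\log\big(f(x_*)/x_*\big)$$
has mean $\Lambda>0$. Put
$$H=\sup h,\qquad K=\lceil4H/\Lambda\rceil,\qquad h_n(\theta)=\sum_{j=1}^nh(\theta-j\omega).$$
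As before, $q$ is a large denominator of $\omega$.

**Step 1.** *There is $c>0$ such that, for all $\theta$ outside a set of measure $e^{-cq}$, some $j\in[q,Kq]$ satisfies $\varphi(\theta-j\omega)\ge x_*$.*

We ignore the countably many $\theta$ whose orbit meets a zero of $g$. Concavity gives $g(\theta)f(x)\ge e^{h(\theta)}\min(x,x_*)$. Iterating this inequality,
$$\varphi(\theta-j\omega)\ge x_*\inf_{n\ge j}e^{h_n(\theta)-h_j(\theta)}.\tag{5.1}$$

For $0<\delta<1$, the function
$$h+\sum_ia_i\log^+\frac{\delta}{\|\cdot-c_i\|_{\mathbb T}}$$
extends continuously and has mean at least $\Lambda$. Its ergodic averages converge uniformly.

Order $q$ consecutive orbit points by their distance to $c_i$. The $(m+1)$-st is at distance at least $m/(4q)$. So all but the nearest contribute at most
$$\sum_{m\ge1}\log^+(4q\delta/m)\le4q\delta$$
to the sum of the corresponding $\log^+$ terms.

Let $a=\sum a_i$ and $Z=\{c_i+j\omega:1\le i\le p,\ 1\le j\le q\}$. Fixing $\delta$ small, we obtain for large $q$
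$$h_q(\theta)\ge\tfrac34\Lambda q+a\log\operatorname{dist}(\theta,Z).$$
Therefore $Y=(\frac23\Lambda q-h_q)^+$ satisfies
$$\int Y\le2apq\,e^{-\Lambda q/(12a)}\le e^{-cq}.$$

By the maximal ergodic theorem, outside a set of measure $e^{-cq}$ we have $\sum_{l=0}^{m-1}Y(\theta-lq\omega)\le m$ for all $m\ge1$. For such $\theta$, it follows that $h_{mq}\ge\Lambda mq/2$ for all $m$. Hence $h_n\ge\Lambda n/2-Hq$ for all $n$.

So $\min_{n\ge q}h_n(\theta)$ is attained at some $j$. Since $h_j\le h_q\le Hq$, we have $j\le Kq$. Now apply (5.1).

Letting $q\to\infty$, we also see that $\varphi>0$ almost everywhere.

**Step 2.** *If $\varphi(\theta_0)>0$, then $\liminf_{j\to\infty}T_{\theta_0,j}(x_*)\ge\varphi(\theta_0)$.*

Put $x_j=\varphi(\theta_0-j\omega)>0$. If $x_j\le x_*$, monotonicity gives $T_{\theta_0,j}(x_*)\ge\varphi(\theta_0)$.

If $x_j>x_*$, compare the orbits of $x_*$ and $x_j$, starting over $\theta_0-j\omega$. Their logarithmic distance never exceeds $\log(X/x_*)$. At each time $i\le j$ with $x_i>x_*$, both orbits lie in $[x_*^2/X,X]$, so this distance contracts by a fixed factor. The number of such times tends to infinity as $j\to\infty$ through indices with $x_j>x_*$. This proves the claim.

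**Step 3.** *For every $\theta_0$ there are radii $r\to0$ along which the average of $|\varphi-\varphi(\theta_0)|$ over $I(\theta_0,r)$ tends to $0$.*

By upper semicontinuity, only a lower bound for $\varphi$ is needed. We may therefore assume that $\varphi(\theta_0)>0$.

At most $pK$ of the distances
$$\|\theta_0-j\omega-c_i\|_{\mathbb T},\qquad 1\le j\le Kq,\quad 1\le i\le p,$$
are smaller than $1/(4q)$. So for some $m\in\{1,\dots,pK+1\}$, none of them lies in $(q^{-4m-4},q^{-4m}]$.

Put $r=q^{-4m-2}$, and replace $\theta_0$ by any $\theta$ with $r/q\le|\theta-\theta_0|\le r$. Each distance greater than $q^{-4m}$ changes by a relative amount at most $q^{-2}$. Each of the remaining distances is at most $r/q^2$, and does not decrease. Hence
$$g(\theta-j\omega)\ge(1-O(q^{-2}))\,g(\theta_0-j\omega)\qquad(1\le j\le Kq).$$
Since $f(tx)\ge tf(x)$ for $0\le t\le1$, it follows that
$$T_{\theta,j}(x_*)\ge(1-O(q^{-1}))\,T_{\theta_0,j}(x_*)\qquad(j\le Kq).$$

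The exceptional set of Step 1 has measure $e^{-cq}=o(r)$. For $\theta$ outside it, take $j$ from Step 1. By Step 2,
$$\varphi(\theta)\ge T_{\theta,j}(x_*)\ge\varphi(\theta_0)-o(1).$$
This holds on a proportion $1-o(1)$ of $I(\theta_0,r)$, as required.

**Step 4: the closure.** By Step 3, the whole graph of $\varphi$ lies in $\operatorname{supp}\mu_\varphi$. Since $\varphi$ vanishes on the dense set $\{c_1+j\omega:j\ge1\}$, the support also contains the zero line.

By Step 3 and Lemma 3.1, the fibres of the support are intervals. Therefore
$$\mathcal A\subset\operatorname{supp}\mu_\varphi\subset\overline{\operatorname{graph}\varphi}\subset\mathcal A .$$
The set $\mathcal A$ has positive area, so the graph has box dimension 2.

**Step 5: the pointwise dimension.** Choose $x'>0$ with $\operatorname{mes}\{\varphi\ge x'\}>3/4$. Let $E_m$ be the set of $\theta$ such that, for all $i$ and all $n\ge1$,
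$$\|\theta-n\omega-c_i\|_{\mathbb T}\ge\frac1{mn^2},\qquad \#\{1\le j\le n:\varphi(\theta-j\omega)\ge x'\}\ge\frac{3n}4-m .$$
By the Borel–Cantelli lemma and Birkhoff's theorem, $\bigcup_mE_m$ has full measure.

For $\theta,\theta'\in E_m$, put $\delta_j=|\log\varphi(\theta-j\omega)-\log\varphi(\theta'-j\omega)|$. Then
$$\delta_{j-1}\le\kappa_j\delta_j+\text{const}\cdot mj^2\,|\theta-\theta'| .$$
Here $\kappa_j$ is a fixed $\kappa<1$ when both values of $\varphi$ at time $j$ are at least $x'$, and $\kappa_j=1$ otherwise.

The first alternative occurs at least $n/2-2m$ times up to time $n$, and at those times $\delta_j\le\log(X/x')$. Iterating gives $\delta_0\le C_m|\theta-\theta'|$.

So $\varphi$ is Lipschitz on $E_m$. As in §4.4, the pointwise dimension is 1 almost everywhere. The information dimension of an exact-dimensional measure on a compact subset of the cylinder equals its pointwise dimension; see [GJ, §2]. ∎

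## 6. Several frequencies: proof of Theorem D

Swapping the two vector coordinates and shifting the phase turns the inverse of a Schrödinger cocycle into the Schrödinger cocycle with frequency $-\omega$. By §§3–4, it therefore suffices to prove property (G) for almost every $\omega$, simultaneously for all $E$ with $L(E)>0$.

We follow Bourgain's scheme for eliminating multiple resonances [Bo2]. We use the following published results. In (c) and (d), the constants $C,c>0$ depend only on the dimensions.

**(a) Large deviations** ([GS]; [Bo1, Ch. 5]). For Diophantine $\omega$ there is $\nu>0$ such that, for each $E$ and $\varepsilon>0$ and all large $N$,
$$\operatorname{mes}\{\Delta_N>\varepsilon N\}\le e^{-N^\nu}.$$

**(b) Avalanche principle** [GS]. Let $Q_1,\dots,Q_m\in\mathrm{SL}(2,\mathbb R)$ satisfy $\|Q_i\|\ge\mu>m$ and $\|Q_i\|\,\|Q_{i+1}\|<\mu^{1/2}\|Q_iQ_{i+1}\|$, with $\mu$ large. Then
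$$\log\|Q_1\cdots Q_m\|=\sum_{i=1}^{m-1}\log\|Q_iQ_{i+1}\|-\sum_{i=2}^{m-1}\log\|Q_i\|+O(m/\mu).$$

**(c)** ([Bo2, Lemma 1.18]; [JLS, Lemma 2.2]). Let $\mathcal Z\subset[0,1]^d\times[0,1]^r$ be semialgebraic of degree $b$. Suppose that all its sections $\mathcal Z_t\subset[0,1]^d$ have measure less than $\eta$. Then the set of $2^r$-tuples of points lying in a common section is semialgebraic. It has degree at most $b^C$ and measure at most $b^C\eta^c$.

**(d)** ([JLS, Lemma 2.4], after [Bo2, Lemma 1.20]). Let $\mathcal S\subset[0,1]^{dK}$ be semialgebraic of degree at most $b$ and measure less than $\eta$. Let $\mathcal N_1,\dots,\mathcal N_K$ be finite sets of positive integers with
$$\min\mathcal N_{i+1}>(b\max\mathcal N_i)^C,\qquad(\max\mathcal N_K)^C<1/\eta .$$
Then the set of $\omega$ such that $(n_1\omega,\dots,n_K\omega)\bmod1\in\mathcal S$ for some $n_i\in\mathcal N_i$ has measure at most $b^C/\min\mathcal N_1$.

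**Lemma 6.1.** *Almost every $\omega$ has the following property. Let $L(E)>0$, let $0<\varepsilon<L(E)$, and let $H\ge3$ be an integer. For all large $\ell$ and every $\theta_0$, there is an integer $a$ with $\ell^2\le a\le\ell^{O(1)}$ such that*
$$\Delta_{2\ell}(\theta_0-j\omega)\le\varepsilon\ell\qquad(a\le j\le a^H).$$

*Proof.* By countability, we may fix $H$ and a bound $|E|\le E_0$.

Regard $\|B_{2\ell}\|_{HS}^2$, the sum of the squares of the entries, as a function of
$$(\theta,\omega',E)\in[-1,1]^d\times[0,1]^d\times[-E_0,E_0].$$
It extends holomorphically, with bound $e^{O(\ell)}$, to a neighbourhood of width comparable to $1/\ell$. So it is within 1 of a real polynomial $P_\ell$ of degree $\ell^{O(1)}$.

Consider parameters $t=(\theta_0,\omega',E,R)$, with $\theta_0\in[0,1]^d$ and $0\le R\le e^{\ell^2}$. Rescale them affinely to $[0,1]^r$, where $r=2d+2$. Put $\eta=e^{-(\log\ell)^2}$.

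Call $t$ *thin* if every closed cube of side $\eta$ in $[0,1]^d$ contains a point $x$ with $P_\ell(\theta_0-x,\omega',E)\ge R+1$. Set
$$\mathcal Z=\{(x,t):t\text{ is thin and }P_\ell(\theta_0-x,\omega',E)\le R\}.$$
This set is closed. By quantitative quantifier elimination [Bo1, Ch. 9], it is semialgebraic of degree $\ell^{O(1)}$.

Each nonempty section $\mathcal Z_t$ lies within distance $\sqrt d\,\eta$ of the proper algebraic set $\{x:P_\ell(\theta_0-x,\omega',E)=R\}$. By the volume bound for such neighbourhoods [W], its measure is at most $\ell^{O(1)}\eta$.

By (c), with $K=2^r$, the $K$-tuples lying in a common section form a set $\mathcal S$ of degree at most $b=\ell^{O(1)}$. Its measure decays faster than any power of $\ell$.

Apply (d) with $\mathcal N_i=[a_i,a_i^H]\cap\mathbb Z$, where
$$a_1=\lceil\ell^2b^C\rceil,\qquad a_{i+1}=\lfloor(ba_i^H)^C\rfloor+1 .$$
All these integers are $\ell^{O(1)}$, so the hypotheses hold for large $\ell$. The excluded frequencies have measure at most $\ell^{-2}$. By the Borel–Cantelli lemma, almost every $\omega$ is Diophantine and is excluded for only finitely many $\ell$.

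For such an $\omega$, take $\omega'=\omega$ and $R=2e^{4\ell L-2\varepsilon\ell}+1$. The inequality $P_\ell<R+1$ implies $\Delta_{2\ell}\ge\varepsilon\ell-O(1)$. By (a), for large $\ell$ it holds only on a set of measure less than $\eta^d$. So $t$ is thin, whatever $\theta_0$ is.

Since $\omega$ is not excluded, some $\mathcal N_i$ contains no $j$ with $j\omega\bmod1\in\mathcal Z_t$. Thus $P_\ell>R$ for all $j\in\mathcal N_i$, which gives $\Delta_{2\ell}(\theta_0-j\omega)\le\varepsilon\ell$. Take $a=a_i$. ∎

We now prove (G). Fix $\theta_0$, $C\ge1$ and $\varepsilon<L/12$. Choose $H\ge3$ with $\nu H>4$. For large $\ell$, take $a$ from Lemma 6.1 and put $n=a^2$.

Since $n\ge\ell^4$, (2.1) shows that
$$\Delta_{2\ell}(\theta-j\omega)\le2\varepsilon\ell\qquad\text{for all }\theta\in I_n\text{ and }a\le j\le a^H .$$
For $m\ge2$ with $a+m\ell\le a^H$, consider the matrices $Q_i=B_\ell(\theta-(a+(i-1)\ell)\omega)$, $1\le i\le m$. They satisfy
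$$\|Q_i\|\le e^{\ell(L+\varepsilon)},\qquad\|Q_iQ_{i+1}\|\ge e^{2\ell(L-\varepsilon)}.$$
Since $m\le\ell^{O(1)}$, (b) applies with $\mu=e^{\ell(L-3\varepsilon)}$. It gives
$$\log\|Q_1\cdots Q_m\|\ge m\ell(L-3\varepsilon)-1 .$$
Consequently, on all of $I_n$,
$$\Delta_N\le3\varepsilon N+O(a+\ell)\le4\varepsilon N\qquad(n\le N\le a^H).$$

By (a), the set where $\Delta_N>4\varepsilon N$ for some $N>a^H$ has measure at most
$$\sum_{N>a^H}e^{-N^\nu}=o\big(e^{-dCa^2}\big)=o(\operatorname{mes}I_n).$$
Since $\varepsilon$ is arbitrary, this proves (G), and with it Theorem D. ∎
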